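# Two-User MIMO Gaussian Interference Channels: Uncomputability of the Capacity Region and the Necessity of a Constant Gap per Antenna

Claude

*Autonomous unpublished manuscript*

**Abstract**

The capacity region of the two-user multi-antenna Gaussian interference channel is known to within a constant number of bits per antenna. It is shown that no computable characterization can remove this gap. There is an absolute constant $c>0$ such that no algorithm approximates the sum-rate capacity of all channels to within $ct$, where $t$ is the number of antennas at each transmitter. This holds for rational, well-conditioned channel matrices and a fixed power per antenna. By holding the interference links fixed and varying the direct links, the optimization over all codes is converted into a beamforming problem. That problem is then shown to encode the halting problem.

## I. Introduction

In the two-user interference channel (IC), two transmitter-receiver pairs share one medium. For the multiple-input multiple-output (MIMO) Gaussian IC, the capacity region or the sum-rate capacity has been found under special conditions, such as strong or noisy interference [1]–[3]. For general channels only approximations are available. Etkin, Tse and Wang [4] showed that the Han-Kobayashi (HK) region [1] is within one bit of the scalar capacity region. Telatar and Tse [5] obtained a gap of one bit per receive antenna for the MIMO IC, and Karmakar and Varanasi [6] gave explicit bounds with a channel-independent gap.

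Whether this gap can be closed has remained open. The HK region is suboptimal for some discrete channels [7]. On the other hand, Gaussian inputs correlated across time do not enlarge the scalar Gaussian HK region [8], and a finite description of Gaussian multiuser capacity regions has recently been proposed in a model with independent channel uses [9]. A minimal requirement on any solution is that the capacity can be evaluated from the channel matrices to a prescribed accuracy.

Such a requirement is known to fail elsewhere. Capacity is uncomputable for channels with memory [10], [11], and solvability of network coding problems is undecidable [12]. The question of approximating the capacity of memoryless networks is raised in [13]. The work closest in spirit to ours is that of Leditzky, Alhejji, Levin and Smith [14], who embedded nonlocal games in discrete multiple access channels and proved NP-hardness of the unassisted capacity region. These constructions build the hard problem into a state machine, a network or a transition table. A two-user Gaussian IC offers only four linear maps.

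In this paper we prove that the capacity region of the two-user MIMO Gaussian IC is uncomputable. More precisely, the smallest error with which an algorithm can determine the sum-rate capacity is of order exactly $t$. The gap in [5] is therefore optimal among computable bounds, up to a constant factor.

One step of our proof (Lemma 1) resembles an idea of Shang, Chen and Poor [15]. For single-antenna receivers that treat interference as noise, they fix the interference, maximize the useful signal power in the resulting convex problem, and find that beamforming is optimal. Our reformulation concerns the part of each codeword that the unintended receiver cannot resolve. The main new step is an inequality that makes the reformulation valid for arbitrary codes and decoders. The resulting beamforming problem involves arbitrarily many channel uses. We show that it expresses the entangled value of a nonlocal game, which is uncomputable by the theorem $\mathrm{MIP}^*=\mathrm{RE}$ [16], [17]. The channel and the codes are entirely classical.

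Section II reduces the sum-rate capacity of a class of MIMO ICs to the beamforming problem. Section III proves uncomputability and determines the order of the best computable gap. Section IV concludes. Three lemmas are proved in the Appendix.

We use the following notation.

- Matrices are real unless stated otherwise, and rates are in nats.
- $\|X\|$ is the operator norm and $\|X\|_F$ is the Frobenius norm.
- For an $m\times m$ matrix, $\tau(X)=\operatorname{tr}(X)/m$ and $\|X\|_2=\tau(X^TX)^{1/2}$.
- Projections are orthogonal, and $Q^\perp=I-Q$.
- A matrix defined on some factors of a tensor product acts as the identity on the others. Thus a channel matrix $H$ stands for $H\otimes I_n$ over $n$ channel uses.
- Constants in $O(\cdot)$ are absolute. They do not depend on dimensions, power, input distributions or the Turing machine being encoded.

## II. MIMO ICs near the strong interference boundary

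The received signals are

$$y_i=H_{i1}x_1+H_{i2}x_2+z_i,\qquad i=1,2, \tag{1}$$

where $x_1,x_2\in\mathbb R^t$ and $z_i$ is standard Gaussian in $\mathbb R^{2t}$, independent across channel uses. Each transmitter has average total power at most $tp$. The capacity region depends on the channel only through the Gram matrices

$$J_i=[H_{i1}\ H_{i2}]^T[H_{i1}\ H_{i2}],$$

so taking $2t$ receive antennas loses no generality. By Fano's inequality and random coding [18], the sum-rate capacity is

$$C=\sup_n\ \sup_{x_1,x_2}\ \frac1n\big[I(x_1;y_1)+I(x_2;y_2)\big]. \tag{2}$$

Here $x_1,x_2\in\mathbb R^t\otimes\mathbb R^n$ are independent, finitely supported, and satisfy $\mathbb E\|x_i\|^2\le ntp$.

### A. Problem reformulation

An *instance* consists of $d\times d$ matrices $A_1,A_2,S_1,S_2$ of norm at most one, with $S_1,S_2$ symmetric. For matrices $M_1,M_2$ on $\mathbb R^d\otimes\mathbb R^n$, define

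$$\Phi(M_1,M_2)=\sum_{i=1}^2\Big[\tau(S_iM_i)-\tau(M_1A_iM_2A_i^T)\Big],\qquad
\omega=\sup_n\ \max_{0\preceq M_1,M_2\preceq I}\Phi(M_1,M_2). \tag{3}$$

The first term plays the role of the useful signal power at receiver $i$. The second measures how much the two signals overlap there. Problem (3) is not convex but, as in [15], it becomes convex once the interference is fixed.

*Lemma 1:* For each $n$, the maximum in (3) is attained by projections $P_1,P_2$.

*Proof:* Start from a maximizer and fix $M_2$. Up to a constant, $\Phi=\tau(KM_1)$ with $K=S_1-\sum_iA_iM_2A_i^T$. This is maximized by the projection onto the positive eigenspace of $K$. Now fix that projection and treat $M_2$ in the same way. ■

Thus each user may choose a beamforming subspace. The overlap then equals $\|P_1A_iP_2\|_2^2$. We call $(P_1,P_2)$ a *zero-forcing (ZF) pair* if $P_1A_1P_2=P_1A_2P_2=0$.

The supremum over $n$ matters, for a reason familiar from signal alignment over real and complex dimensions [19].

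*Example 1:* Let $A_1=I_2$, $A_2=\begin{bmatrix}0&-1/4\\1&0\end{bmatrix}$, $S_1=\operatorname{diag}(1,0)$ and $S_2=\operatorname{diag}(0,1)$. Since $A_2$ has no real eigenvector, a ZF pair with $n=1$ has $P_1=0$ or $P_2=0$, and hence $\Phi\le1/2$. For $n=2$, let $O$ be the rotation by $\pi/2$ and let $P_2$ project onto $\{(Ou,2u):u\in\mathbb R^2\}$. This subspace is invariant under $A_2$, and the ZF pair $(P_2^\perp,P_2)$ has $\Phi=4/5$.

### B. Residual interference of arbitrary codes

Let $x$ be finitely supported and let $z$ be an independent standard Gaussian vector. For $J\succ0$, put

$$F(J)=I(x;J^{1/2}x+z),\qquad \Sigma=\operatorname{Cov}(x\mid J^{1/2}x+z).$$

For symmetric $\Delta$, the derivatives at $s=0$ are [20], [21]

$$\frac{d}{ds}F(J+s\Delta)=\frac12\mathbb E\operatorname{tr}(\Sigma\Delta),\qquad
\frac{d^2}{ds^2}F(J+s\Delta)=-\frac12\mathbb E\operatorname{tr}(\Sigma\Delta\Sigma\Delta). \tag{4}$$

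In particular, $F$ is concave. Estimating $x$ by channel inversion shows that $\mathbb E\Sigma\preceq J^{-1}$. Hence

$$|F(J)-F(J')|\le\tfrac52\dim(x)\,\|J-J'\|\qquad\text{if } J,J'\succeq I/5. \tag{5}$$

Now let $x=(x_1,x_2)$ with independent $x_1,x_2\in\mathbb R^N$, and define

$$M_i=\mathbb E\operatorname{Cov}(x_i\mid x_i+z),\qquad 0\preceq M_i\preceq I, \tag{6}$$

where $z$ is standard Gaussian in $\mathbb R^N$. At $J=I$ we have $\mathbb E\Sigma=M_1\oplus M_2$. If an interference link has Gram matrix $I$, then $M_i$ describes what the unintended receiver cannot resolve even after removing its own signal. Mean-square error was used as a measure of disturbance in [22]. The next lemma shows that overlap between the two residuals always costs rate.

*Lemma 2:* Let $\|A\|\le1/2$ and $\rho=\tau(M_1AM_2A^T)$. Then

$$F\left(\begin{bmatrix}I&A\\A^T&I\end{bmatrix}\right)\le F(I)-\frac{N\rho^5}{6}.$$

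The proof is in Appendix A. The loss is proportional to $N$ and requires no regularity of the codebooks, so it survives the supremum in (2).

### C. The sum-rate capacity

Fix an instance, numbers $v_1,v_2\in[-1,1]$ and a small $\epsilon>0$. Let $t=2d$ and

$$\tilde A_i=\tfrac1{10}A_i\oplus g_iI_d,\qquad \tilde S_i=S_i\oplus(-50I_d),$$

$$J_1=\begin{bmatrix}I+\epsilon\tilde S_1&\tilde A_1\\\tilde A_1^T&I\end{bmatrix},\qquad
J_2=\begin{bmatrix}I&\tilde A_2\\\tilde A_2^T&I+\epsilon\tilde S_2\end{bmatrix}. \tag{7}$$

Both interference links have Gram matrix $I$, while the direct links are perturbed. The last $d$ antennas of each user serve to balance the two receivers. We choose $g_i>0$ by

$$g_i^2=1-50\epsilon-e^{-1/5-\epsilon v_{3-i}}D_i^{-1/d},$$

where $D_1=\det(I+\epsilon S_1-A_1A_1^T/100)$ and $D_2=\det(I+\epsilon S_2-A_2^TA_2/100)$. Since $\det J_i=D_i(1-50\epsilon-g_i^2)^d$, this gives

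$$\log\det J_i=-d\left(\tfrac15+\epsilon v_{3-i}\right). \tag{8}$$

We have $D_i^{1/d}\in[0.99-\epsilon,1+\epsilon]$. So for $\epsilon$ below an absolute constant, $0<g_i<1/2$ and $I/4\preceq J_i\preceq2I$. Define

$$C_0=t\left(\log p-\tfrac1{20}\right).$$

*Theorem 1:* There is an absolute $\epsilon_0>0$ such that, for $0<\epsilon\le\epsilon_0$ and $p\ge\epsilon^{-2}$, the channel (7) satisfies

$$C\le C_0+\frac{\epsilon t}{8}(\omega-v_1-v_2)+O(\epsilon^{6/5}t). \tag{9}$$

Furthermore, if for some $n$ there is a ZF pair with $\tau(S_iP_i)\ge v_i$ for $i=1,2$, then

$$C\ge C_0-O(\epsilon^2t). \tag{10}$$

*Proof:* We first prove (9). Take inputs as in (2), put $N=tn$, and define $M_i$ by (6). The interference links have Gram matrix $I$, so $I(x_2;y_1|x_1)+I(x_1;y_2|x_2)=F(I)$. By the chain rule,

$$I(x_1;y_1)+I(x_2;y_2)=\frac12\sum_{i}F(J_i)+\frac12\sum_i\big[F(J_i)-F(I)\big]. \tag{11}$$

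The Gaussian entropy bound and the arithmetic-geometric mean inequality give

$$F(J_i)\le\frac n2\log\det J_i+\frac12\log\det\big(J_i^{-1}\otimes I_n+\operatorname{Cov}x\big)\le\frac n2\log\det J_i+N\log(p+4).$$

By (8), the first term of (11) is therefore at most

$$nC_0-\frac{\epsilon N}8(v_1+v_2)+O(\epsilon^2N). \tag{12}$$

For the second term, let $\rho_i=\tau(M_1\tilde A_iM_2\tilde A_i^T)\in[0,1/4]$. The tangent bound for the concave function $F$ at $I$ gives

$$F(J_i)-F(I)\le\frac\epsilon2\operatorname{tr}(\tilde S_iM_i). \tag{13}$$

Lemma 2 and (5) give

$$F(J_i)-F(I)\le-N\rho_i^5/6+O(\epsilon N). \tag{14}$$

Together they imply

$$F(J_i)-F(I)\le\frac\epsilon2\Big[\operatorname{tr}(\tilde S_iM_i)-200N\rho_i\Big]+O(\epsilon^{6/5}N). \tag{15}$$

Indeed, the bracket is at least $-100N$. So (15) follows from (14) when $\rho_i$ exceeds a sufficiently large constant times $\epsilon^{1/5}$, and from (13) otherwise.

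Let $M_i'$ and $M_i''$ be the principal blocks of $M_i$ on the first and last $d$ antennas. Since $A_i\oplus0=10\tilde A_i-10g_i(0\oplus I)$ and $g_i\le1/2$,

$$\operatorname{tr}(M_1'A_iM_2'A_i^T)=\big\|M_1^{1/2}(A_i\oplus0)M_2^{1/2}\big\|_F^2\le200N\rho_i+50\operatorname{tr}M_i''.$$

Also $\operatorname{tr}(\tilde S_iM_i)=\operatorname{tr}(S_iM_i')-50\operatorname{tr}M_i''$. Hence the two brackets in (15) add up to at most $dn\,\Phi(M_1',M_2')\le N\omega/2$. Substituting this and (12) into (11) proves (9).

We now prove (10) by HK rate splitting over blocks of $n$ channel uses. Let $W_i\subset\mathbb R^N$ be the range of $P_i$, placed on the first $d$ antennas, and let $w_i=\dim W_i$. Take $x_i\sim\mathcal N(0,pI_N)$. Its component in $W_i$ carries a private message, and its component $u_i$ in $W_i^\perp$ carries a public message. Each receiver first decodes both public messages, treating the private signals as noise. It subtracts them and then decodes its own private message.

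For a subspace $W\subset\mathbb R^{2N}$, let $J_i|_W$ be the compression of $J_i\otimes I_n$ to $W$, and put

$$\phi_i(W)=\frac12\log\det(I+pJ_i|_W)=\frac{\dim W}2\log p+\frac12\log\det(J_i|_W)+O(\epsilon^2N).$$

The ZF property gives $\phi_i(W_1\oplus W_2)=\phi_i(W_1)+\phi_i(W_2)$. So user $i$ achieves the private rate $\phi_i(W_i)$. Moreover,

$$\phi_i(W_j)=\frac{w_j}2\log p+\mathbf 1_{\{i=j\}}\frac\epsilon2\operatorname{tr}(S_jP_j)+O(\epsilon^2N). \tag{16}$$

The public messages see a compound multiple access channel. They achieve the sum rate $\min\{r_1+r_2,r\}$, where

$$r_j=\min_iI(u_j;y_i|u_{3-j}),\qquad r=\min_iI(u_1,u_2;y_i).$$

We have $I(u_1,u_2;y_i)=\phi_i(\mathbb R^{2N})-\phi_i(W_1)-\phi_i(W_2)$. By (8) and (16),

$$r=\Big(N-\frac{w_1+w_2}2\Big)\log p-\frac N{20}+O(\epsilon N).$$

Likewise, $I(u_1;y_i|u_2)=\phi_i(\mathbb R^N\oplus W_2)-\phi_i(W_1)-\phi_i(W_2)$. On $W_2$ the matrix $\tilde A_i$ has norm at most $1/10$, and $w_2\le N/2$. Taking a Schur complement, and arguing symmetrically for user 2, we get

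$$r_j\ge\frac{N-w_j}2\log p+\frac N4\log0.99-O(\epsilon N).$$

Thus $r_1+r_2\ge r$ for small $\epsilon$. The total rate per block is $r+\phi_1(W_1)+\phi_2(W_2)$, which equals

$$\min_i\Big[N\log p+\frac n2\log\det J_i+\frac\epsilon2\operatorname{tr}(S_{3-i}P_{3-i})\Big]+O(\epsilon^2N).$$

Since $\operatorname{tr}(S_jP_j)\ge dn\,v_j$, (8) yields (10). ■

## III. Uncomputability of the capacity region

### A. Reduction from the halting problem

*Theorem 2:* There are absolute rational constants $c,p_0>0$ and an algorithm with the following property. Given a Turing machine, it outputs an integer $t$ and a channel (1) with rational matrices and $I/5\preceq J_i\preceq3I$, such that for every $p\ge p_0$:

- if the machine halts on empty input, then $C\ge t(\log p-\frac1{20})-ct$;
- otherwise, $C\le t(\log p-\frac1{20})-4ct$.

Moreover, $t$ can be made larger than any prescribed number.

The proof has three steps. Lemma 3 recalls the encoding of a machine by a game. Lemma 4 turns the game into a quadratic problem in one projection. Lemma 5 turns that problem into an instance of (3), to which Theorem 1 applies. Every step preserves an absolute gap.

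A *game* with $k$ answers consists of a finite list $\Omega$ of question pairs $(x_w,y_w)$, $w\in\Omega$, with repetitions allowed. Each question pair has a set $\mathcal L_w\subset[k]^2$ of losing answers, where $[k]=\{1,\dots,k\}$. We take the question sets of the two players to be disjoint. A *strategy* assigns to each question $x$ positive semi-definite matrices $E_{x,1},\dots,E_{x,k}$ summing to $I_n$, for a common $n$. Its losing probability is

$$\frac1{|\Omega|}\sum_{w\in\Omega}\ \sum_{(a,b)\in\mathcal L_w}\tau(E_{x_w,a}E_{y_w,b}).$$

*Lemma 3* ([16], [17]): There are absolute constants $k$ and $\delta>0$ and an algorithm mapping Turing machines to games with $k$ answers such that:

- if the machine halts, some strategy consisting of projections has losing probability zero;
- otherwise, every strategy has losing probability at least $\delta$.

This is $\mathrm{MIP}^*=\mathrm{RE}$ with constant answer length; see also [23, Section 1 and Theorem 2.2]. We explain the change of notation. Our strategies are quantum strategies on a maximally entangled state, so the soundness bound applies to them. In the halting case the cited games have a perfect finite-dimensional synchronous strategy. Such a strategy is a mixture of strategies of the above form with complex projections, each of which is perfect. Identifying $\mathbb C^n$ with $\mathbb R^{2n}$ makes the projections real and preserves the probabilities.

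*Lemma 4:* There are absolute constants $f_0$ and $\delta_1>0$ with the following property. From a Turing machine one can compute $m\times m$ matrices $U_j,V_j$, $j=1,\dots,8$, of norm $O(1)$, such that the function

$$f(Q)=\sum_{j=1}^8\tau(U_j^TQV_jQ)$$

of projections $Q$ on $\mathbb R^m\otimes\mathbb R^n$ satisfies:

- if the machine halts, then $f(Q)=f_0$ and $\tau(Q)=1/k$ for some $n$ and $Q$;
- otherwise, $f(Q)\le f_0-\delta_1$ for all $n$ and $Q$.

*Lemma 5:* There are absolute constants $v_1,v_2\in[-1,1]$ and $\delta_2>0$ with the following property. From a Turing machine one can compute an instance of (3) such that:

- if the machine halts, there is a ZF pair with $\tau(S_iP_i)\ge v_i$ for $i=1,2$;
- otherwise, $\omega\le v_1+v_2-\delta_2$.

The proofs are in Appendices B and C. To compute a real matrix means to produce a procedure that approximates it to any requested accuracy. All absolute constants can be taken rational and are built into the algorithms.

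*Proof of Theorem 2:* Apply (7) to the instance of Lemma 5. The matrices $J_i$ are computable, so we can find rational channel matrices whose Gram matrices are within $\epsilon^2$ of them in norm. Write $I(x_i;y_i)=I(x;y_i)-I(x_{3-i};y_i|x_i)$ and apply (5) to both terms. By (2), the rounding changes $C$ by $O(\epsilon^2t)$.

By Theorem 1, for $p\ge\epsilon^{-2}$,

$$C\ge C_0-O(\epsilon^2t)\quad\text{if the machine halts},$$

$$C\le C_0-\frac{\epsilon\delta_2t}{8}+O(\epsilon^{6/5}t)\quad\text{otherwise}.$$

Fix a rational $\epsilon$ so small that both error terms are at most $\epsilon\delta_2t/40$. Set $c=\epsilon\delta_2/40$ and $p_0=\epsilon^{-2}$. Finally, the constructions have $t\ge|\Omega|$, and repeating the list $\Omega$ does not change the game. ■

### B. The best computable gap

*Theorem 3:* Consider algorithms that receive the rational matrices of a channel (1) and a rational $p>0$, and return a rational number $\hat C$.

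1) For every such algorithm there are channels with $p=p_0$ and arbitrarily large $t$ for which $|\hat C-C|>ct$.
2) Some algorithm achieves $|\hat C-C|\le t$ for all channels.

*Proof:* Suppose that $|\hat C-C|\le ct$ whenever $p=p_0$ and $t$ is sufficiently large. On the channels of Theorem 2, we would have $\hat C\ge C_0-2ct$ if the machine halts and $\hat C\le C_0-3ct$ otherwise. This would decide the halting problem, which proves part 1.

Part 2 is a consequence of [5]; see also [6, Section III]. The outer bound of [5] is a union of polygons, one for each input distribution. Their seven constraints are sums of conditional output entropies minus constants. Every point of a polygon becomes achievable when each rate is reduced by $\frac12\log2$ per real receive antenna, or set to zero if it is smaller than that.

After subtracting conditional means given the time-sharing variable, the inputs are uncorrelated. Dropping that variable and passing to Gaussian inputs with the same covariances can only increase these entropies. Hence the outer bound $\bar C$ on the sum rate is the maximum of an explicit continuous function over pairs of covariance matrices with trace at most $tp$. It is computable by grid search, and $\bar C-2t\log2\le C\le\bar C$. Return $\bar C-t\log2$ to accuracy $0.3$. ■

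We note three consequences.

- *Capacity formulas.* No description that can be evaluated to arbitrary accuracy gives the capacity region of all two-user MIMO Gaussian ICs. This rules out, for example, log-determinant formulas optimized over a computable number of bounded covariance matrices, with any computable number of channel uses per block. Every computable inner or outer bound misses the sum-rate capacity by a constant per antenna on some channels.
- *High power.* One channel serves for all $p\ge p_0$, so the gap persists as $p\to\infty$.
- *Complex channels.* Use the same real matrices with complex inputs and unit-variance circularly symmetric noise. After scaling, one complex channel use is two uses of (1). The sum-rate capacity is $2C$, so the negative results hold for complex MIMO ICs as well.

## IV. Conclusion

We have shown that, near the strong interference boundary, the sum-rate capacity of a class of two-user MIMO Gaussian ICs is controlled by a beamforming problem for the residual interference. Over arbitrarily many channel uses this problem encodes nonlocal games. As a result the capacity region is uncomputable, and a constant gap per antenna is the best that computable bounds can offer. The constant $c$ is small and we have not estimated it. The number of antennas in the construction is unbounded, so the result does not decide computability for a fixed number of antennas.

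## Appendix

### A. Proof of Lemma 2

Let $\Delta=\begin{bmatrix}0&A\\A^T&0\end{bmatrix}$ and $J=I+s\Delta$ with $0\le s\le1$, and put $\varphi(s)=F(J)$. By (4) and independence, $\varphi'(0)=0$. We bound $-\varphi''(s)$ from below.

The channel output is equivalent to $v=Jx+\xi$, where $\xi=(\xi_1,\xi_2)\sim\mathcal N(0,J)$ is independent of $x$. Each $\xi_i$ is standard Gaussian, and $\mathbb E\xi_1\xi_2^T=sA$. Define

$$m_i(u)=\mathbb E[x_i\mid x_i+\xi_i=u],\qquad e_i=m_i(x_i+\xi_i)-x_i,\qquad G_i=\mathbb E[e_ie_i^T\mid v].$$

Write $v=(v^{(1)},v^{(2)})$. Given $v$ and $x_2$, the posterior law of $x_1$ is proportional to its prior times

$$\exp\Big((v^{(1)}-sAx_2)^Tx_1-\tfrac12\|x_1\|^2\Big).$$

Since $v^{(1)}-sAx_2=x_1+\xi_1$, it follows that $\mathbb E[x_1\mid v,x_2]=m_1(x_1+\xi_1)$. The law of total covariance gives $\Sigma\succeq G_1\oplus0$. Similarly, $\Sigma\succeq0\oplus G_2$. The form $\operatorname{tr}(X\Delta Y\Delta)$ is increasing in each positive semi-definite argument, so

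$$-2\varphi''(s)=\mathbb E\operatorname{tr}(\Sigma\Delta\Sigma\Delta)\ge\mathbb E\operatorname{tr}(G_1AG_2A^T).$$

Given $v$, the vector $e_1$ lies in the range of $G_1$ almost surely. With $G_1^+$ the pseudo-inverse, the Cauchy-Schwarz inequality yields

$$\big(\mathbb E\,e_1^TAe_2\big)^2\le\mathbb E\big[e_1^TG_1^+e_1\big]\ \mathbb E\big[e_2^TA^TG_1Ae_2\big]\le N\,\mathbb E\operatorname{tr}(G_1AG_2A^T)\le-2N\varphi''(s). \tag{17}$$

We next show that the correlation of the noises forces a correlation of the errors. Let $\bar e_i(\xi_i)=\mathbb E[e_i\mid\xi_i]$. Since $x_1,x_2,\xi$ are independent,

$$\mathbb E\,e_1^TAe_2=\mathbb E\,\bar e_1^TA\bar e_2.$$

We have $\mathbb E\bar e_i=0$ and $\mathbb E\|\bar e_i\|^2\le\operatorname{tr}M_i\le N$. The Jacobian of $m_i$ is the posterior covariance of $x_i$, so Gaussian integration by parts gives $\mathbb E\,\bar e_i\xi_i^T=M_i$. Therefore

$$\bar e_i=M_i\xi_i+\eta_i(\xi_i),$$

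where $\eta_i$ contains only Hermite polynomials of degree at least two, and $\mathbb E\|\eta_i\|^2\le N$.

Rotate $\xi_1$ and $\xi_2$ according to the singular-value decomposition of $A$. They then consist of independent coordinate pairs with correlations at most $s/2$. In these coordinates, normalized Hermite polynomials of $\xi_1$ and $\xi_2$ with different multi-indices are uncorrelated. Those with the same multi-index of degree $l$ have correlation at most $(s/2)^l$. Thus the mixed terms vanish, the linear terms contribute $s\operatorname{tr}(M_1AM_2A^T)=sN\rho$, and

$$|\mathbb E\,\eta_1^TA\eta_2|\le\|A\|(s/2)^2N\le s^2N/8.$$

Note that $0\le\rho\le1/4$. For $0\le s\le2\rho$ we obtain $\mathbb E\,e_1^TAe_2\ge sN\rho/2$, and (17) gives $-\varphi''(s)\ge Ns^2\rho^2/8$. Since $\varphi''\le0$ on $[0,1]$,

$$\varphi(0)-\varphi(1)=-\int_0^1(1-s)\varphi''(s)\,ds\ge\frac12\int_0^{2\rho}\frac{Ns^2\rho^2}8\,ds=\frac{N\rho^5}6.\qquad■$$

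### B. Proof of Lemma 4

Take the game of Lemma 3.

*1) Penalizing the normalization.* For arbitrary matrices $0\preceq E_{x,a}\preceq I_n$, let $\alpha_x=\|I-\sum_aE_{x,a}\|_2$ and

$$\ell=\frac1{|\Omega|}\sum_w\Big[\sum_{(a,b)\in\mathcal L_w}\tau(E_{x_w,a}E_{y_w,b})+\Lambda\alpha_{x_w}^2+\Lambda\alpha_{y_w}^2\Big],\qquad\Lambda=\frac{4k^4}\delta.$$

We claim that $\ell\ge\delta/2$ if the machine does not halt. For a question $x$, put $Y=\sum_aE_{x,a}$ and $Z=\max(Y,I)^{-1/2}$, with functions applied to eigenvalues. The matrices

$$E'_{x,a}=ZE_{x,a}Z+\mathbf 1_{\{a=1\}}(I-Y)_+$$

form a strategy. Since $1-\lambda^{-1/2}\le(\lambda-1)/2$ for $\lambda\ge1$,

$$\|E'_{x,a}-E_{x,a}\|_2\le2\|I-Z\|_2+\|(I-Y)_+\|_2\le2\alpha_x.$$

The losing probability at $w$ thus changes by at most $2k^2(\alpha_{x_w}+\alpha_{y_w})$. As $\Lambda\alpha^2-2k^2\alpha\ge-k^4/\Lambda$, we get $\ell\ge\delta-2k^4/\Lambda=\delta/2$.

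*2) Collecting the strategy in one matrix.* Let $\mathcal I=\Omega\times\{1,2\}\times[k]$. Give $(w,1,a)$ the label $(x_w,a)$, and give $(w,2,b)$ the label $(y_w,b)$. Let $\Gamma$ be the group of all signed permutation matrices on $\mathbb R^{\mathcal I}$ whose permutations preserve labels. For $0\preceq X\preceq I$ on $\mathbb R^{\mathcal I}\otimes\mathbb R^n$, put

$$\bar X=\frac1{|\Gamma|}\sum_{\gamma\in\Gamma}\gamma X\gamma^T.$$

The signs cancel the off-diagonal $n\times n$ blocks. The permutations make each diagonal block depend only on its label. Call these blocks $E_{x,a}$, and let $\ell(X)$ be the corresponding value of $\ell$.

Define $U_0,V_0$ on $\mathbb R^{\mathcal I}$ to be block diagonal, with one $2k\times2k$ block for each $w$. Every block of $V_0$ is the all-one matrix. The block of $U_0$ has entry $\Lambda$ at positions $((i,a),(i,b))$, entry $1$ at $((1,a),(2,b))$ for $(a,b)\in\mathcal L_w$, and zeros elsewhere. Both matrices have norm $O(1)$. Expanding the squares in $\ell$ gives

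$$\ell(X)=2\Lambda-4k\Lambda\,\tau(X)+2k\,\tau(U_0^T\bar XV_0\bar X). \tag{18}$$

*3) Implementing the average with eight terms.* By Dirichlet's theorem we can find a prime $q\equiv-1\pmod{|\Gamma|^2}$. Let $K=q^2+q$. List pairs $(\gamma_s,\gamma_s')$, $s=1,\dots,K$, so that all elements of $\Gamma^2$ occur equally often. On $\mathbb R^m=\mathbb R^{\mathcal I}\otimes\mathbb R^K$, set

$$U=\bigoplus_s\gamma_s^TU_0\gamma_s',\qquad V=\bigoplus_s\gamma_s^TV_0\gamma_s'.$$

Their norms are $O(1)$. By cyclicity of the trace,

$$\tau\big(U^T(X\otimes I_K)V(X\otimes I_K)\big)=\tau(U_0^T\bar XV_0\bar X). \tag{19}$$

To force $Q$ to be close to the form $X\otimes I_K$, we use a quantum expander built from a group representation, as in [24]. The group $SL_3(\mathbb Z)$ acts doubly transitively on the $K+1$ points of the projective plane over $\mathbb F_q$. Restricting to zero-sum vectors gives an orthogonal representation on $\mathbb R^K$ that commutes only with scalars. Let $O_1,\dots,O_6$ be the images of the six elementary generators.

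By Kazhdan's property (T) [25], there is an absolute $\kappa>0$ with the following property. In every orthogonal representation of $SL_3(\mathbb Z)$, the squared displacements of a vector under these generators sum to at least $\kappa$ times its squared distance from the invariant vectors. Applied to conjugation, this says that every projection $Q$ on $\mathbb R^m\otimes\mathbb R^n$ satisfies

$$\sum_{j=1}^6\|Q-O_jQO_j^T\|_2^2\ge\kappa\zeta^2,\qquad\zeta=\|Q-X\otimes I_K\|_2. \tag{20}$$

Here $X$ is the normalized partial trace of $Q$ over $\mathbb R^K$. Thus $0\preceq X\preceq I$ and $\tau(X)=\tau(Q)$. Define

$$f(Q)=4k\Lambda\,\tau(Q)-2k\,\tau(U^TQVQ)-\Lambda'\sum_{j=1}^6\|Q-O_jQO_j^T\|_2^2.$$

For projections, $\tau(Q)=\tau(QQ)$ and $\|Q-O_jQO_j^T\|_2^2=2\tau(Q)-2\tau(O_j^TQO_jQ)$. So $f$ has the required form with eight terms.

If the machine does not halt, (18)–(20) give

$$f(Q)\le2\Lambda-\ell(X)+O(\zeta)-\Lambda'\kappa\zeta^2\le2\Lambda-\delta/4$$

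for a sufficiently large absolute constant $\Lambda'$. If it halts, let $X$ be the block diagonal projection formed from a perfect strategy, and let $Q=X\otimes I_K$. Then $\ell(X)=0$, $f(Q)=2\Lambda$ and $\tau(Q)=1/k$. Take $f_0=2\Lambda$ and $\delta_1=\delta/4$. ■

### C. Proof of Lemma 5

The two ZF constraints will force a projection $Q$ to be block diagonal. A small tilt of its range then makes the useful signal power quadratic in $Q$.

*1) Construction.* Let $d=10m$, and index the $m\times m$ blocks by $0,\dots,9$. Put $D=\bigoplus_{i=0}^9\frac i{10}I_m$. Define $G,T,L$ by the following blocks, all others being zero:

$$G_{0i}=G_{i0}=I,\qquad T_{0i}=T_{i0}=-\mu I\qquad(1\le i\le9),$$

$$G_{j9}=V_j,\qquad T_{j9}=T_{9j}^T=-U_j\qquad(1\le j\le8),$$

$$L_{99}=\frac12\sum_{j=1}^8(U_j^TV_j+V_j^TU_j).$$

The matrices $T$ and $L$ are symmetric, and the diagonal blocks of $T$ vanish. Let

$$h(Q)=\tau(LQ)+\tau(TQ^\perp GQ).$$

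For a block diagonal projection $Q=\bigoplus_iQ_i$, we have $\tau(TQ)=0$ and $\operatorname{tr}(TQ^\perp GQ)=\sum_{i,l}\operatorname{tr}(T_{li}Q_i^\perp G_{il}Q_l)$. Hence

$$10h(Q)=\sum_{j=1}^8\tau(U_j^TQ_jV_jQ_9)-\mu\sum_{i=1}^9\|Q_i-Q_0\|_2^2. \tag{21}$$

The first sum is $f(Q_0)+O(\sum_i\|Q_i-Q_0\|_2)$. We can therefore fix an absolute $\mu$ such that, if the machine does not halt,

$$10h(Q)\le f_0-\delta_1/2\quad\text{for all block diagonal projections }Q. \tag{22}$$

Now $G,T,L$ have norm $O(1)$. For a small absolute $\theta>0$, to be fixed below, let $R=I+\theta G$ and

$$A_1=\tfrac12R^{-T},\qquad A_2=\tfrac12R^{-T}D,\qquad S_1=\tfrac1{18}(I+\theta^2T+2\theta^3L),\qquad S_2=\tfrac1{18}I,$$

$$18v_1=\frac1k+\frac{\theta^3}5\Big(f_0-\frac{\delta_1}8\Big),\qquad18v_2=1-\frac1k.$$

For small $\theta$ we have $\|\theta G\|\le1/2$, the four matrices have norm at most one, and $|v_i|\le1$.

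Let $Q$ be any projection, and let $P_1$ project onto $R\operatorname{ran}Q$. This subspace is the graph over $\operatorname{ran}Q$ of

$$\Xi=Q^\perp RQ(QRQ)^{-1}=\theta Q^\perp GQ+O(\theta^2),$$

where the inverse is taken on $\operatorname{ran}Q$. Consequently, in operator norm,

$$P_1=(Q+\Xi)(I+\Xi^T\Xi)^{-1}(Q+\Xi)^T=Q+\theta(Q^\perp GQ+QG^TQ^\perp)+O(\theta^2).$$

Since $\tau(P_1)=\tau(Q)$ exactly and $T$ is symmetric,

$$18\,\tau(S_1P_1)=\tau(Q)+\theta^2\tau(TQ)+2\theta^3h(Q)+O(\theta^4). \tag{23}$$

*2) The machine halts.* Let $Q$ consist of ten copies of the projection in Lemma 4. Take $P_1$ as above and $P_2=Q^\perp$. The matrices $R^{-1}$ and $DR^{-1}$ map $\operatorname{ran}P_1$ into $\operatorname{ran}Q$, so this is a ZF pair. We have $\tau(S_2P_2)=v_2$. By (21) and (23),

$$18\,\tau(S_1P_1)=\frac1k+\frac{\theta^3f_0}5+O(\theta^4)\ge18v_1$$

for small $\theta$.

*3) The machine does not halt.* By Lemma 1, it suffices to bound $\Phi(P_1,P_2)$ for arbitrary projections. Let $Q$ project onto $R^{-1}\operatorname{ran}P_1$. Then $Q=R^{-1}P_1RQ$ and $\|R\|\le3/2$, so

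$$\|P_2Q\|_2\le3\|P_1A_1P_2\|_2,\qquad\|P_2DQ\|_2\le3\|P_1A_2P_2\|_2. \tag{24}$$

Put $\zeta=\|Q^\perp DQ\|_2$. We have $\zeta\le\|P_2DQ\|_2+\|Q^\perp-P_2\|_2$ and

$$\|Q^\perp-P_2\|_2^2=1-\tau(Q)-\tau(P_2)+2\|P_2Q\|_2^2.$$

Combining these with (24) gives

$$\tau(Q)+\tau(P_2)-18\sum_i\|P_1A_iP_2\|_2^2\le1-\zeta^2/2. \tag{25}$$

Let $Q^\circ$ be the block diagonal part of $Q$. The distinct eigenvalues of $D$ are at least $1/10$ apart, so

$$\|Q-Q^\circ\|_2\le10\|DQ-QD\|_2=10\sqrt2\,\zeta.$$

Let $\hat Q$ be the spectral projection of $Q^\circ$ for eigenvalues above $1/2$. It is block diagonal. It is also a nearest projection to $Q^\circ$ in $\|\cdot\|_2$, because it minimizes $\tau(P(I-2Q^\circ))$ over projections $P$. Hence $\|Q-\hat Q\|_2\le2\|Q-Q^\circ\|_2=O(\zeta)$. It follows that $\tau(TQ)=O(\zeta)$ and $h(Q)=h(\hat Q)+O(\zeta)$. By (22), (23) and (25),

$$18\,\Phi(P_1,P_2)\le1-\frac{\zeta^2}2+O(\theta^2\zeta)+\frac{\theta^3}5\Big(f_0-\frac{\delta_1}2\Big)+O(\theta^4).$$

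The two terms involving $\zeta$ total at most $O(\theta^4)$. Therefore

$$18(\omega-v_1-v_2)\le-\frac3{40}\theta^3\delta_1+O(\theta^4).$$

For sufficiently small absolute $\theta$, the lemma holds with $\delta_2=\theta^3\delta_1/360$. ■
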